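\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}[subsubsection]{Theorem}
\newtheorem{Pp}[subsubsection]{Proposition}
\newtheorem{Lm}[subsubsection]{Lemma}
\newtheorem{Cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[subsubsection]{Remark}

\newcommand{\ssec}{\subsection}
\newcommand{\sssec}{\subsubsection}
\newcommand{\on}{\operatorname}
\newcommand{\Qlb}{\bar{\mathbb Q}_\ell}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\gm}{\mathfrak m}
\newcommand{\gn}{\mathfrak n}
\newcommand{\bc}{\mathbf c}
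\newcommand{\Bun}{\on{Bun}}
\newcommand{\Coh}{\on{Coh}}
\newcommand{\Pic}{\on{Pic}}
\newcommand{\Jac}{\on{Jac}}
\newcommand{\Aut}{\on{Aut}}
\newcommand{\Per}{\on{Per}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\End}{\on{End}}
\newcommand{\Ext}{\on{Ext}}
\newcommand{\Sym}{\on{Sym}}
\newcommand{\RG}{\on{R\Gamma}}
\newcommand{\GL}{\on{GL}}
\newcommand{\SL}{\on{SL}}
\newcommand{\PGL}{\on{PGL}}
\newcommand{\Fr}{\on{Fr}}
\newcommand{\tr}{\on{tr}}
\newcommand{\ad}{\on{ad}}
\newcommand{\wt}{\widetilde}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Supports and distribution of periods]{Supports and distribution of periods of automorphic sheaves for $\PGL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the periods of cuspidal automorphic sheaves for $\PGL_n$ against an arbitrary simple perverse sheaf over a finite field. We prove that the local systems with nonzero period form an irreducible family satisfying a Lang--Weil estimate, whose exponent is given by the cohomological amplitude of the period. On this family, however thin, the period obeys a Sato--Tate law. The results apply to periods along any reductive subgroup, spherical or not.
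\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\sssec{} Let $X$ be a smooth projective geometrically connected curve of genus $g\ge 2$ over $\mathbb F_q$. Let $G=\PGL_n$ with $n\ge2$, let $\Bun$ be the stack of $G$-bundles on $X$, and put $N=\dim\Bun=(n^2-1)(g-1)$. An irreducible rank $n$ local system $E$ with trivial determinant has a cuspidal Hecke eigensheaf $\Aut_E$ on $\Bun$ (\cite{FGV,G}). Its period against a complex $K$ is, up to a Tate twist,
$$
\Per_E(K)=\RG_c(\Bun,K\otimes\Aut_E)[-N].
$$
The period along a subgroup $H$ is the case where $K$ is the direct image of the constant sheaf on $\Bun_H$. One wants to know the set of $E$ on which a period is nonzero, and its values there. In this paper we describe the size of this set and the distribution of these values for all $K$ at once, as the field of constants grows.

Our starting point is Lysenko's calculation \cite{L1} of the linear periods, which geometrises \cite{FJ}. These periods live on the thin set of symplectic local systems. There they are products of an $L$-value at the edge of the critical strip and a coefficient of the standard $L$-function. For spherical $H$ the conjectures of \cite{SV,BZSV} predict an answer of a similar shape; see \cite{FW,CW,CDMN} for recent progress on particular spherical varieties. For a general $H$, let alone a general $K$, no formula in terms of $L$-functions is available.

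Results for all test sheaves are known when $\Bun$ is replaced by a commutative group and $\Aut_E$ by a character sheaf. These are the generic vanishing theorems of Kr\"amer--Weissauer, Schnell and Weissauer (\cite{KW,Sc,W}), and the equidistribution theorems of Katz, Forey--Fres\'an--Kowalski and Zurbuchen (\cite{K2,FFK,Z}). They rest on the group law and on the existence of a space of characters. In our case there is no group law, and no moduli space of $\ell$-adic local systems of finite type. That these local systems should nevertheless be counted like the points of a variety is an idea of Drinfeld and Deligne (\cite{Dr,De}). For the set of all irreducible unramified local systems of a given rank it was confirmed by Yu \cite{Y}.

\sssec{} Here is an informal account of the results. Let $x$ be a simple perverse sheaf on $\Bun$, and let $Z_x$ be the set of $E$ with $\Per_E(x)\neq0$. Assume that $Z_x$ is nonempty. Let $a$ be the least integer such that $\Per_E(x)$ lies in degrees $[-a,a]$ for some $E\in Z_x$. Put $Q=q^m$. We prove the following.
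\begin{itemize}
\item The sets $Z_x$ are the irreducible closed subsets of a Noetherian topology on the set of local systems. If $Z_x$ is stable under the $m$-th power of Frobenius, the number of fixed points in it is $Q^{N-a}(1+O(Q^{-1/2}))$.
\item Cohomology in a degree $i$ with $|i|>a$ occurs for only $O(Q^{N-|i|-1})$ of these fixed points.
\item The normalized Frobenius classes on $H^a\Per_E(x)$, $E\in Z_x$, become equidistributed in a compact Lie group, which acts irreducibly on this space.
\end{itemize}
The point is that these statements hold for every $a$. The periods that detect functoriality, such as the linear ones, have $a>0$, so a statement about almost all cusp forms says only that they vanish. For the linear periods we show that $a$ is half the codimension of the symplectic deformations among all deformations of $E$ with trivial determinant.

We do not identify the compact groups, and we do not treat ramified local systems or other reductive groups.

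The proof has three steps.

\medskip\noindent
{\scshape Step 1)} Using the Fourier expansion, we show that every $x$ as above is a shifted direct summand of a Hecke translate of one sheaf $\delta$, whose period is one-dimensional. So these $x$ generate a rigid tensor category on which each $\Per_E$ is a tensor functor. As in \cite{KW}, the hard Lefschetz theorem makes the structure constants symmetric.

\medskip\noindent
{\scshape Step 2)} The Grothendieck ring of this category resembles a Hecke algebra with its Kazhdan--Lusztig basis. We apply to it Lusztig's theory of cells and truncated convolution (\cite{Lu1,Lu2}). The cells turn out to be the supports, the integer $a$ is Lusztig's $a$-function, and truncated convolution on a cell is a Tannakian category.

\medskip\noindent
{\scshape Step 3)} Our cells are infinite and there are no simple reflections, so Lusztig's arguments give only part of what is needed. The missing input is a Parseval identity: if the period of $x$ is nonzero for a single $E$, then the trace function of $x$ is asymptotically cuspidal. We prove it with a Hecke operator that nearly kills the Eisenstein spectrum. Operators that kill it exactly were used by Lindenstrauss and Venkatesh \cite{LV}; ours has to be of bounded complexity as $m$ grows.

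\sssec{Organization} Section~\ref{S_main} contains the statements. The three steps occupy Sections~\ref{S_gen}, \ref{S_cells} and \ref{S_Pars}. The theorems are derived from them in Sections~\ref{S_count}--\ref{S_lin}.

\ssec{Notation} Let $k=\mathbb F_q$, let $k_m\subset\bar k$ be its extension of degree $m$, and $Q=q^m$. Fix a prime $\ell\nmid q$ and an identification $\Qlb\simeq\mathbb C$, to which all weights refer. Write $\Omega$ for the canonical bundle of $X$ and $\Jac$ for its Jacobian. Fix a nontrivial character $\psi$ of $k$, extended to $k_m$ by the trace. Set $K\la i\ra=K[i](i/2)$.

Sheaves and cohomology are taken over $\bar k$, and $F$ denotes pull-back by Frobenius. A Weil structure on $K$ over $k_m$ is an isomorphism $F^mK\simeq K$; its trace function is $t_K$. Our complexes are bounded and constructible on quasi-compact open substacks, and admit a Weil structure with integer weights over some $k_m$. A simple perverse sheaf with a Weil structure is pure by \cite{La}. Unless stated otherwise, we give it a Weil structure of weight $0$ over the smallest possible field. We use the decomposition and relative hard Lefschetz theorems for representable projective morphisms of stacks with affine stabilizers (\cite{BBD,Su}).

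Implied constants may depend on everything except $m$ and $E$.

\section{Main results}\label{S_main}

\ssec{Supports of periods}

\sssec{} Let $\Sigma$ be the set of isomorphism classes of irreducible rank $n$ local systems on $X_{\bar k}$ that have trivial determinant and are fixed by a power of $F$. For $Z\subset\Sigma$ let $Z_m$ be the set of its elements fixed by $F^m$. Each of them has $n$ Weil structures over $k_m$ with trivial determinant, all pure of weight $0$. Write $\wt Z_m$ for the set of these Weil local systems, so $|\wt Z_m|=n|Z_m|$.

For $E\in\Sigma$ the perverse sheaf of \cite{FGV,G} descends to a perverse sheaf $\Aut_E$ on $\Bun$, because $\det E$ is trivial. Set
$$
\cA_E=\Aut_E\la -N\ra,\qquad \Per_E(K)=\RG_c(\Bun,K\otimes\cA_E).
$$
For $E\in\wt\Sigma_m$ let $f_E$ be the trace function of $\cA_E$. Up to scalars, these are the unramified cuspidal eigenforms for $G$ over $k_m(X)$ that remain cuspidal after all extensions of constants. If $K$ has a Weil structure over $k_m$, set
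$$
\chi_K(E)=\tr(\Fr,\Per_E(K))=\sum_{M\in\Bun(k_m)}\frac{t_K(M)f_E(M)}{|\Aut M|}.
$$

For a simple perverse sheaf $x$ let $Z_x=\{E\in\Sigma\mid\Per_E(x)\ne0\}$. Call $x$ \emph{null} if $Z_x$ is empty. Let $\cB$ be the set of isomorphism classes of the remaining simple perverse sheaves. Write $a_E(x)$ for the highest degree of $\Per_E(x)$; it is $-\infty$ if $E\notin Z_x$.

\begin{Thm}\label{Th_LW}
i) For $x\in\cB$ the cohomology of $\Per_E(x)$ has total dimension bounded independently of $E$. It is pure of weight $0$, and $\dim H^i=\dim H^{-i}$.

ii) The sets $Z_x$, $x\in\cB$, are the irreducible closed subsets of a Noetherian topology on $\Sigma$.

iii) The integer $a=\min_{E\in Z_x}a_E(x)$ depends only on $Z=Z_x$; call it the \emph{codimension} of $Z$. One has $0\le a\le N$, and a proper irreducible closed subset of $Z$ has codimension greater than $a$.

iv) If $F^mZ=Z$ then
$$
|Z_m|=Q^{N-a}\bigl(1+O(Q^{-1/2})\bigr).
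$$
Otherwise $|Z_m|=O(Q^{N-a-1})$.
\end{Thm}

The purity in i) is close to the duality theorems of \cite{AGKRRV}, which we do not use. The set $\Sigma$ itself is irreducible of codimension $0$. The codimension of a closed subset means the least codimension of its components. The next result is an arithmetic counterpart for $\Bun$ of Schnell's codimension bounds on abelian varieties \cite{Sc}.

\begin{Thm}\label{Th_van}
Let $x\in\cB$, let $a$ be the codimension of $Z_x$, and let $|i|>a$. The set of $E$ with $H^i\Per_E(x)\neq0$ lies in a closed subset of codimension greater than $|i|$. Consequently, for every perverse sheaf $K$ and every $i$,
$$
|\{E\in\Sigma_m\mid H^i\Per_E(K)\ne0\}|=O(Q^{N-|i|}).
$$
\end{Thm}

By Theorem~\ref{Th_LW}, the last exponent is attained for $K=x$ and $i=a$.

\ssec{Distribution of a period on its support}

\begin{Thm}\label{Th_ST}
Let $Z\subset\Sigma$ be irreducible and closed, of codimension $a$. Let $x_1,\ldots,x_r$ be distinct elements of $\cB$ with $Z_{x_j}=Z$. There exist a nonempty open $O\subset Z$, a compact Lie group $\Gamma_c$ with pairwise nonisomorphic irreducible representations $\rho_1,\ldots,\rho_r$, an integer $m_0$, and Weil structures of weight $0$ on the $x_j$ over $k_{m_0}$, with the following properties for $m_0\mid m$.

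i) To each $E\in\wt O_m$ is attached a conjugacy class $\theta_E$ in $\Gamma_c$ such that $\rho_j(\theta_E)$ has the same eigenvalues as $Q^{-a/2}\Fr$ on $H^a\Per_E(x_j)$. Moreover,
$$
\chi_{x_j}(E)=(-1)^aQ^{a/2}\bigl(\tr\rho_j(\theta_E)+O(Q^{-1/2})\bigr).
$$

ii) These classes become equidistributed for the Haar measure. More precisely, for every nontrivial irreducible representation $\rho$ of $\Gamma_c$,
$$
\frac1{|\wt O_m|}\sum_{E\in\wt O_m}\tr\rho(\theta_E)=O(Q^{-1/2}).
$$
\end{Thm}

The complement of $O$ accounts for a proportion $O(Q^{-1})$ of $Z_m$.

\ssec{Relation with the classical theory}

\sssec{} Let $\cY$ be a stack of finite type over $k$ with a representable morphism $\pi:\cY\to\Bun$. Set
$$
P_{\cY}(f)=\sum_{y\in\cY(k_m)}\frac{f(\pi(y))}{|\Aut y|}.
$$
The cusp forms are supported on a fixed quasi-compact open substack. So this includes the period along any reductive subgroup $H\subset G$, and its restriction to any component of $\Bun_H$.

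\begin{Cor}\label{Cor_H}
There is $m_0$ such that one of the following holds. Either $P_{\cY}(f_E)=0$ for all $m_0\mid m$ and all $E\in\wt\Sigma_m$, or there are an integer $e$ and constants $C_1,C_2>0$ such that
$$
C_1Q^e\le|\{E\in\wt\Sigma_m\mid P_{\cY}(f_E)\neq0\}|\le C_2Q^e
$$
for all large $m$ divisible by $m_0$.
\end{Cor}

The jump loci $\{E\mid\dim H^0(X,V_E)\ge j\}$, for $V$ a representation of $\SL_n$, are closed (Remark~\ref{Rem_jump}). So Theorems~\ref{Th_LW} and \ref{Th_ST} also apply to the families of cusp forms defined by poles of Langlands $L$-functions.

\ssec{Application: linear periods} For $n=2s$ let $Z^{sp}\subset\Sigma$ be the set of $E$ that admit a symplectic form $\wedge^2E\to\Qlb$.

\begin{Thm}\label{Th_lin}
Let $s\ge2$. The set $Z^{sp}$ is closed and nonempty, and all its irreducible components have codimension $c=(g-1)(2s^2-s-1)$. Hence
$$
|Z^{sp}_m|=\bigl(\kappa_m+O(Q^{-1/2})\bigr)\,Q^{(g-1)\dim\on{Sp}_{2s}},
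$$
where $\kappa_m$ is the number of components fixed by $F^m$.
\end{Thm}

One expects $Z^{sp}$ to be irreducible; we do not prove this.

\section{Hecke translates of one sheaf}\label{S_gen}

\noindent
The purpose of this section is Proposition~\ref{Pp_gen}, which expresses any simple perverse sheaf through Hecke translates of $\delta$, modulo null sheaves.

\ssec{Generalities about $\Aut_E$}

\sssec{}\label{s_Hecke} A \emph{Hecke datum} is a triple $\gm=(I,V,\cF)$, where $I$ is a finite set, $V$ is a representation of $\SL_n^I$, and $\cF$ is a complex on $X^I$. Let $\on{H}_V$ be the Hecke functor from complexes on $\Bun$ to complexes on $X^I\times\Bun$. Set
$$
\gm*K=\on{pr}_!(\cF\otimes\on{H}_VK),\qquad H_E(\gm)=\RG(X^I,\cF\otimes V_E).
$$
Write $\gm\otimes\gn$ for the external product of two data, so $(\gm\otimes\gn)*K=\gm*(\gn*K)$.

The sheaf $\Aut_E$ is functorial in $E$ and cuspidal. It is a Hecke eigensheaf, compatibly with the composition of Hecke functors, with permutations of $I$, and with restriction to diagonals (\cite[Sections 1, 7, 9]{FGV}, \cite{G}, \cite{G2}). Moving the Hecke functor from $K$ to $\cA_E$, with the appropriate convention for $\on{H}_V$, gives an isomorphism
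\begin{equation}\label{eq_eigen}
\Per_E(\gm*K)\simeq H_E(\gm)\otimes\Per_E(K).
\end{equation}
It is natural in $V,\cF,K$ and has the same compatibilities. If $V$ and $\cF$ are equivariant under a group $S$ of permutations of $I$, then $S$ acts on both sides, and we may take invariants.

Call $\gm$ \emph{pure} if $\cF$ is perverse and pure of weight $0$. If $K$ is also perverse and pure of weight $0$, then $\gm*K$ is the direct image of such a perverse sheaf under a projective morphism. So $(\gm*K)^S$ is a locally finite direct sum of shifted simple perverse sheaves, in which $y[i]$ and $y[-i]$ have the same multiplicity. Likewise $H_E(\gm)^S$ is pure, with symmetric Betti numbers.

The total dimension of $H_E(\gm)$ is bounded independently of $E$. To see this, reduce to perverse $\cF$ and use induction on the dimension of its support. The weak Lefschetz theorem bounds the cohomology in nonzero degrees. The Euler characteristic equals $\chi(X^I,\cF)\dim V$ by a theorem of Deligne \cite{I}, which bounds the remaining degree.

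\sssec{} We view $G$-bundles as vector bundles up to twists by line bundles. For a flag of subbundles $M_1\subset M_2\subset\ldots$ with $M_i$ of rank $i$, write $L_i=M_i/M_{i-1}$. Let $e_i\in\Ext^1(L_{i+1},L_i)$ be the class of $M_{i+1}/M_{i-1}$.

Let $M^0=\Omega^{n-1}\oplus\ldots\oplus\Omega\oplus\cO$. Let $U\subset\Bun$ be the quasi-compact open substack where the Harder--Narasimhan polygon, normalized to total slope $0$, lies on or below that of $M^0$. If $M\notin U$, two consecutive slopes of $M$ differ by more than $2g-2$. The corresponding step $M'\subset M$ has $\Ext^1(M/M',M')=0$, so the stalk of $\cA_E$ at $M$ vanishes by cuspidality. Thus $\Per_E(K)$ depends only on $K|_U$.

If $K$ is perverse, $\RG_c(U,K\otimes\Aut_E)$ is dual to $\on{RHom}(K,\mathbb D\Aut_E)$, which lies in degrees $\ge 0$. Hence
\begin{equation}\label{eq_N}
a_E(x)\le N\qquad\text{for all } x\in\cB,\ E\in\Sigma.
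\end{equation}

The point $M^0$ is closed in $U$. Indeed, its Harder--Narasimhan stratum is closed in $U$. In this stratum it is cut out by the conditions $L_i\simeq L_{i+1}\otimes\Omega$ and $e_i=0$, because $H^1(X,\Omega^j)=0$ for $j\ge2$. Let $\delta$ be the intersection cohomology sheaf of the closure of $M^0$ in $\Bun$.

\begin{Lm}\label{Lm_delta}
One has $\Per_E(\delta)\simeq\Qlb$ canonically.
\end{Lm}
\begin{proof}
Let $\cM$ be the stack of pairs $(M,\Omega^{n-1}\hookrightarrow M)$ with $\deg M=\deg M^0$; it has dimension $0$. Let $\cQ$ be the stack of bundles with a complete flag and isomorphisms $L_i\simeq\Omega^{n-i}$. By Laumon's construction (\cite{FGV,G}; see \cite[Section 2.1]{L1}), the pull-back of $\cA_E$ to $\cM$ is the $!$-direct image of $\mathcal L_\psi(\sum e_i)\la\dim\cQ\ra$ under $\cQ\to\cM$.

The point of $\cM$ given by $M^0$ has the same automorphism group $\Gm^{n-1}\ltimes R$ as $M^0\in\Bun$, where $R$ is unipotent. Its preimage in $\cQ$ is $BR$, where $e_i=0$. Since $\dim\cQ=n-1-\dim R$, we get
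$$
\Per_E(\delta)=\RG_c(BR,\Qlb)\la\dim\cQ-(n-1)-\dim R\ra=\Qlb. \qedhere
$$
\end{proof}

\ssec{Null complexes}

\sssec{} Call a complex \emph{null} if all simple constituents of its perverse cohomology over $U$ are restrictions of null sheaves. A complex that vanishes on $U$ is null.

By a \emph{trace function} on a stack we mean an integral combination of functions $t_K$, considered for all $m$ at once, where each $K$ is a Weil complex extended by zero from a quasi-compact open substack. By Chebotarev's theorem, applied on a smooth cover with connected fibres, a trace function on $\Bun$ determines a class in the Grothendieck group of Weil sheaves on $U$. So it makes sense to call a trace function null. We write $\equiv$ for congruence modulo null trace functions. For a simple perverse sheaf $x$, from now on $t_x$ denotes its trace function on $U$ extended by zero.

\begin{Lm}\label{Lm_null}
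i) The functors $(\gm*\,\cdot\,)^S$ preserve null complexes.

ii) Let $0<j<n$, and let $\phi$ be a trace function on $(\Bun_j\times\Bun_{n-j})/\Pic X$. Then the Eisenstein series $M\mapsto\sum_{M'\subset M}\phi(M',M/M')$ is null.
\end{Lm}
\begin{proof}
i) The restriction of $\gm*K$ to $U$ depends only on the restriction of $K$ to a quasi-compact open substack. By d\'evissage we may assume $\gm$ pure and $K$ simple. Then $\gm*K$ is a sum of shifted simple perverse sheaves, and all its periods vanish by (\ref{eq_eigen}).

ii) Consider Laumon's stack of pairs $M'\subset M$, up to twists, where $M'$ is any subsheaf of rank $j$. Its map $\mathfrak p$ to $\Bun$ is projective once the degrees are fixed. Its map $\mathfrak q$ to $(\Bun_j\times\Coh_{n-j})/\Pic X$ is smooth. Extend $\phi$ by zero. Over $U$ our series is then a finite combination of trace functions of complexes $\mathfrak p_*\mathfrak q^*K$ with $K$ simple and perverse. These complexes are sums of shifted simple perverse sheaves, so it suffices to show that their periods vanish. For this it suffices that $\mathfrak q_!\mathfrak p^*\cA_E=0$.

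Take a point $(M',M''\oplus T)$ with $M''$ locally free and $T$ torsion. A point of the fibre of $\mathfrak q$ consists of a locally free extension $\bar M'$ of $T$ by $M'$ and an extension of $M''$ by $M'$. For fixed $\bar M'$, the stack of the latter extensions is an affine bundle over the stack of extensions of $M''$ by $\bar M'$. The integral of $\cA_E$ over this last stack vanishes by cuspidality.
\end{proof}

\ssec{The Fourier expansion}

\sssec{} Let $\cD$ be the scheme of collections $D=(D_1,\ldots,D_{n-1})$ of effective divisors. Define the Poincar\'e series
$$
W_D(M)=\sum\psi\Bigl(\sum_i\la\alpha_i,e_i\ra\Bigr).
$$
The outer sum is over the complete flags in $M$ and the maps $\alpha_i:L_i\to L_{i+1}\otimes\Omega$ with divisor $D_i$; the pairing is Serre duality. View $D$ as a divisor with values in the dominant weights of $\SL_n$. Let $T_D$ be the product of the Hecke operators attached to the corresponding irreducible representations. By the formula of Shintani and Casselman--Shalika, $W_D=\pm Q^{b/2}T_DW_0$, with an integer $b$ that is constant on each component of $\cD$.

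\begin{Pp}\label{Pp_gen}
Let $x$ be a simple perverse sheaf with a Weil structure over $k$. There are $h\ge1$ and a trace function $\phi$ on $\cD$ such that
$$
c_m\,t_x\equiv\Phi:=\sum_D\phi(D)W_D,\qquad\text{where } c_m=|\Jac(k_m)|\,\frac{Q^h-1}{Q-1}.
$$
Moreover, $\Phi$ is congruent to a $\ZZ[Q^{\pm1/2}]$-linear combination of the trace functions of complexes $(\gm*\delta)^S|_U$ with $\gm$ pure.
\end{Pp}
\begin{proof}
For $1\le j\le n$ let $\cZ_j$ be the stack classifying, up to a simultaneous twist, the following data: line bundles $L_1,\ldots,L_j$, nonzero maps $\alpha_i:L_i\to L_{i+1}\otimes\Omega$ for $i<j$, a bundle $M''$ of rank $n-j$, and an extension $e$ of $M''$ by $L_j$. For a trace function $\phi$ on $\cZ_j$ set
$$
\Phi_j(\phi)(M)=\sum\phi(L_\bullet,\alpha_\bullet,M/M_j,e)\,\psi\Bigl(\sum_{i<j}\la\alpha_i,e_i\ra\Bigr).
$$
The sum is over the flags $M_1\subset\ldots\subset M_j\subset M$ and the maps $\alpha_i$, and $e$ is the class of $M/M_{j-1}$.

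The sheaf $x$ lives on one component of $\Bun$. Represent the points of $U$ in this component by bundles of one large degree. Then $h=\dim\Hom(L,M)$ is the same for all these $M$ and all $L$ of degree $0$, so each $M$ has exactly $c_m$ invertible subsheaves of degree $0$. The number of those with a given saturation $L_1$ is the number of effective divisors of degree $\deg L_1$. Hence $c_mt_x=\Phi_1(\phi)$ for some trace function $\phi$.

Let $j<n$, and write $z=(L_\bullet,\alpha_\bullet,M'')$. Fourier inversion on $\Ext^1(M'',L_j)$ gives
$$
\phi(z,e)=\sum_{\alpha:L_j\to M''\otimes\Omega}\hat\phi(z,\alpha)\,\psi(\la\alpha,e\ra).
$$
Here $\hat\phi$ is again a trace function, as one sees by stratifying according to $\dim\Ext^1(M'',L_j)$. The term $\alpha=0$ contributes to $\Phi_j(\phi)$ an Eisenstein series in $(M_j,M/M_j)$, which is null. A nonzero $\alpha$ is the same as a line subbundle $L_{j+1}\subset M''$ with a nonzero map $\alpha_j$, and then $\la\alpha,e\ra=\la\alpha_j,e_j\ra$. So $\Phi_j(\phi)\equiv\Phi_{j+1}(\hat\phi)$. Since $\cZ_n=\cD$, the first claim follows.

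The function $W_0$ is supported on the bundles having a flag with $L_i\simeq L_{i+1}\otimes\Omega$. Such a flag is the Harder--Narasimhan flag, and there
$$
W_0=\prod_i(Q\cdot 1_{e_i=0}-1).
$$
Expand the product. A term that does not involve $e_j$ is an Eisenstein series in $(M_j,M/M_j)$. Hence $W_0\equiv Q^{n-1}1_{M^0}$, which is $\pm Q^{b/2}t_\delta$ for some integer $b$.

Stratify $\cD$ by the type of $D=\sum_{i\in I}\lambda_iP_i$, the points $P_i$ being distinct. A stratum is the quotient of the complement of the diagonals in $X^I$ by the group $S$ of permutations preserving $(\lambda_i)$. Let $\phi$ be the trace function of a sheaf on this stratum. Then $\sum\phi(D)T_D$ is the effect on functions of $(\gm*\,\cdot\,)^S$, where $V=\boxtimes V^{\lambda_i}$ and $\cF$ is the pull-back of the sheaf, extended by zero. Passing to the graded pieces of the perverse and weight filtrations of $\cF$ and using Lemma~\ref{Lm_null}~i), we get the second claim.
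\end{proof}

\section{The tensor category and its cells}\label{S_cells}

\ssec{The category $\cT$}

\sssec{} Let $\mathbf R$ be the free $\ZZ[v^{\pm1}]$-module with basis $\cB$. To a Weil complex $K$ attach the class
$$
[K]=\sum_{i,w}(-1)^i(-v)^{-w}\,[\on{gr}^W_w\,{}^pH^i(K|_U)]\in\mathbf R,
$$
the null constituents being discarded. So $[x\la1\ra]=vx$. Proposition~\ref{Pp_gen}, applied over a finite extension of $k$, gives for each $x\in\cB$ a relation
\begin{equation}\label{eq_rel}
c(v)\,x=\sum_ic_i(v)\,[(\gm_i*\delta)^{S_i}],\qquad c(v)\neq0,
\end{equation}
with pure data $\gm_i$. In particular, a shift of $x$ is a direct summand of $\gm*\delta$ for some pure $\gm$.

It follows that $\Per_E(x)$ is a shifted summand of $H_E(\gm)$, so its dimension is bounded. It is also pure of weight $0$. Indeed, the spectral sequence of the perverse filtration of $\gm*\delta$ is Frobenius equivariant and degenerates. Moreover, over a finite extension, a twist of $x$ of weight $i$ is a Weil subsheaf of some ${}^pH^i(\gm*\delta)$, and it is a direct summand over $\bar k$.

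\sssec{} Define a category whose objects are the finite direct sums of shifts of pure data. A morphism $\gm\to\gn$ is a family of graded linear maps $H_E(\gm)\to H_E(\gn)$, $E\in\Sigma$, induced by some morphism $\gm*\delta\to\gn*\delta$. Here we use (\ref{eq_eigen}) and Lemma~\ref{Lm_delta}. Let $\cT$ be the idempotent completion of this category. Thus $\cT$ is a subcategory of the category of families of graded vector spaces indexed by $\Sigma$, and $F$ acts on it.

Each $x\in\cB$ defines an object of $\cT$, with fibre $\Per_E(x)$ at $E$. The space $\Hom_{\cT}(x,y[i])$ is a quotient of the image of $\Ext^i(x,y)$ in $\Ext^i(x|_U,y|_U)$. So it is finite-dimensional, and
\begin{equation}\label{eq_hom}
\Hom_{\cT}(x,y[i])=0\ \text{ for } i<0,\qquad
\Hom_{\cT}(x,y)=\begin{cases}\Qlb,&x=y,\\0,&x\ne y.\end{cases}
\end{equation}
By the Krull--Schmidt theorem, every object of $\cT$ is a direct sum of objects $x[i]$, with well defined multiplicities. So $\mathbf R$ is the split Grothendieck group of $\cT$.

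\begin{Lm}
The category $\cT$ is a rigid symmetric tensor subcategory of the category of families of graded vector spaces. Its unit $\mathbf 1$ is $\delta$.
\end{Lm}
\begin{proof}
If $\varphi:\gm*\delta\to\gm'*\delta$ induces the family $(\varphi_E)$, then $\gn*\varphi$ induces $(\on{id}\otimes\varphi_E)$. The commutativity of Hecke functors induces the symmetry.

The dual of $\gm=(I,V,\cF)$ is $\gm^\vee=(I,V^*,\mathbb D\cF)$. Indeed, let $\Delta$ be the diagonal of $X^I$ and $\omega$ its dualizing complex. Consider the maps
$$
\Delta_*\Qlb\to\cF\boxtimes\mathbb D\cF\to\Delta_*\omega,\qquad \Qlb\to V\otimes V^*\to\Qlb,
$$
together with $\Qlb\to\RG(X^I,\Qlb)$ and $\RG(X^I,\omega)\to\Qlb$. They give morphisms $\delta\to(\gm\otimes\gm^\vee)*\delta\to\delta$. On periods these induce the coevaluation and the evaluation of Poincar\'e duality.
\end{proof}

Write $xy=\sum_zh_{x,y}^z\,z$ for the product in $\mathbf R$. The Laurent polynomials $h_{x,y}^z$ have nonnegative coefficients.

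\begin{Lm}\label{Lm_sym}
The Poincar\'e polynomials of the $\Per_E(x)$ and the polynomials $h_{x,y}^z$ are invariant under $v\mapsto v^{-1}$. The dual $x^\vee$ of $x\in\cB$ belongs to $\cB$.
\end{Lm}
\begin{proof}
Let the bar denote the involution of $\mathbf R$ that inverts $v$ and fixes $\cB$. Let $\lambda$ be either the Poincar\'e polynomial of the fibre at $E$, or multiplication by some $y\in\cB$. Put $r_i=[(\gm_i*\delta)^{S_i}]$. By Section~\ref{s_Hecke}, both $r_i$ and $\lambda(r_i)$ are bar-invariant. Applying the bar and $\lambda$ to (\ref{eq_rel}) in the two possible orders gives
$$
\bar c\,\lambda(x)=\sum_i\bar c_i\lambda(r_i)=\bar c\,\overline{\lambda(x)}.
$$
This proves the first claim. The object $x^\vee$ is indecomposable, so it is some $y[i]$. The symmetry of Betti numbers forces $i=0$.
\end{proof}

This completes the proof of Theorem~\ref{Th_LW}~i).

\ssec{Cells}

\sssec{} Write $y\preceq x$ if a shift of $y$ is a summand of $x\otimes u$ for some $u\in\cB$. This is a preorder, and its equivalence classes are the \emph{cells}. Write $y\prec x$ if, in addition, the two cells differ. If $y\preceq x$ then $Z_y\subset Z_x$, so a cell $\bc$ has a well defined support $Z_\bc$. Since $x$ is a summand of $x\otimes x^\vee\otimes x$, cells are stable under duality.

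The space $\Hom(\mathbf 1,x\otimes x^\vee)$ is the line spanned by the coevaluation. So exactly one indecomposable summand $d_x[a(x)]$ in a decomposition of $x\otimes x^\vee$ receives a nonzero map $\eta_x$ from $\mathbf 1$. The element $d_x\in\cB$ plays the role of a Duflo involution; compare \cite{Lu1,MM}.

\begin{Lm}\label{Lm_Duflo}
i) The element $d=d_x$ and the integer $a=a(x)\ge 0$ depend only on the cell $\bc$ of $x$, and $d\in\bc$. If $y\prec x$ then $a(y)>a(x)$.

ii) For $y\preceq x$ the map $\eta_x\otimes y:y\to d[a]\otimes y$ is split injective.

iii) For $u,y\in\cB$ one has $\deg h_{u,y}^d\le a$. The coefficient of $v^a$ is $1$ if $u=y^\vee\in\bc$, and $0$ otherwise.
\end{Lm}
\begin{proof}
The triangle identity for duals shows that $\eta_x\otimes x$ is split injective. So $x\preceq d_x\preceq x$. The splitting passes to $x\otimes u$ and to its summands, which gives ii).

Let $y\preceq x$. A retraction $d_x[a(x)]\otimes y\to y$ is adjoint to a map $d_x[a(x)]\to y\otimes y^\vee$, whose composition with $\eta_x$ is the coevaluation of $y$. Hence $\eta_y$ factors through $\eta_x$, by a nonzero map $d_x[a(x)]\to d_y[a(y)]$. By (\ref{eq_hom}) we get $a(y)\ge a(x)\ge0$, and $a(y)=a(x)$ implies $d_x=d_y$. This proves i).

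A summand $d[j]$ of $u\otimes y$ yields a nonzero element of
$$
\Hom(\mathbf 1,(u\otimes y)[a-j])=\Hom(u^\vee,y[a-j]).
$$
So $j\le a$. If $j=a$ then $u^\vee=y$, the summand has multiplicity one, and $d_y=d$. This proves iii).
\end{proof}

\sssec{} Fix a cell $\bc$, with its $d$ and $a$. Set
$$
A=A(\bc)=\max\{\deg h_{x,y}^z\mid x,y,z\in\bc\}.
$$
Taking fibres at some $E\in Z_\bc$ and using (\ref{eq_N}), we see that $a\le A\le2N$. We will prove in Section~\ref{S_count} that $A=a$. For $x\in\cB$ and $y,z\in\bc$ let $\gamma_{x,y}^z$ be the coefficient of $v^A$ in $h_{x,y}^z$.

\begin{Lm}\label{Lm_gamma}
Let $x\in\cB$ and $y,z\in\bc$. Then $\deg h_{x,y}^z\le A$, with strict inequality if $x\notin\bc$. If $x\in\bc$ then $\gamma_{x,y}^z=\gamma_{y,z^\vee}^{x^\vee}$.
\end{Lm}
\begin{proof}
Computing the coefficient of $d$ in $xyz^\vee$ in two ways gives
$$
\sum_uh_{x,y}^u\,h_{u,z^\vee}^d=\sum_uh_{y,z^\vee}^u\,h_{x,u}^d.
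$$
Only elements $u$ with $d\preceq u\preceq y$ contribute, and these lie in $\bc$. By Lemma~\ref{Lm_Duflo}~iii), the right side has degree at most $A+a$. Its coefficient of $v^{A+a}$ is $\gamma_{y,z^\vee}^{x^\vee}$ if $x\in\bc$, and $0$ otherwise.

On the left side there is no cancellation, and the term $u=z$ has degree $\deg h_{x,y}^z+a$. So $\deg h_{x,y}^z\le A$ for all $z\in\bc$. It follows that the coefficient of $v^{A+a}$ on the left side is $\gamma_{x,y}^z$.
\end{proof}

Let $J$ be the free abelian group on $\bc$, with the product $x\circ y=\sum_z\gamma_{x,y}^zz$. This product is nonzero, commutative and associative, and duality is an automorphism of it.

\begin{Lm}\label{Lm_lower}
If $x\in\bc$ and $x\circ J\ne0$, then $a_E(x)\ge A$ for all $E\in Z_\bc$.
\end{Lm}
\begin{proof}
Applying Lemma~\ref{Lm_gamma} twice and dualizing gives $\gamma_{x,y}^z=\gamma_{x^\vee,z}^y$. So multiplication by $x$ commutes with its transpose, which is multiplication by $x^\vee$. Being nonzero, it is not nilpotent. Hence for every $r$ the object $x^{\otimes r}$ has a summand $z[-(r-1)A]$ with $z\in\bc$. This gives $r\,a_E(x)\ge(r-1)A$ for all $r$.
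\end{proof}

\sssec{} Call a subset of $Z_\bc$ \emph{generic} if it is the complement of a finite union of sets $Z_y$ with $y\prec\bc$. A property holds for generic $E$ if it holds on some generic subset. We do not yet know that generic subsets are nonempty.

\begin{Lm}\label{Lm_upper}
i) Let $x\in\cB$. For generic $E\in Z_\bc$ one has $a_E(x)\le A$, with strict inequality if $x\notin\bc$.

ii) Let $x,y\in\bc$. For generic $E\in Z_\bc$ one has
$$
H^A\Per_E(x)\otimes H^A\Per_E(y)\simeq\bigoplus_{z\in\bc}H^A\Per_E(z)^{\oplus\gamma_{x,y}^z}.
$$
\end{Lm}
\begin{proof}
i) Put $B=A$ if $x\in\bc$, and $B=A-1$ otherwise. Let $r=N+1$, and consider the summands $z[-i]$ of $d\otimes x^{\otimes r}$. Those with $z\prec\bc$ have zero fibre at generic $E$. If $z\in\bc$, then $z$ arises through a chain of $r$ multiplications by $x$ that stays in $\bc$, so $i\le rB$ by Lemma~\ref{Lm_gamma}. Since $a_E(d)\ge0$, the bound (\ref{eq_N}) gives $r\,a_E(x)\le rB+N$. Hence $a_E(x)\le B$.

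ii) Apply i) to $x$, to $y$ and to the summands of $x\otimes y$, and take the part of degree $2A$.
\end{proof}

\section{The Parseval identity}\label{S_Pars}

\sssec{} Equip $\Bun(k_m)$ with the measure $|\Aut M|^{-1}$. The functions $f_E$, $E\in\wt\Sigma_m$, have distinct Hecke eigenvalues, so they are pairwise orthogonal. The Rankin--Selberg formula (\cite[Section 0.3]{L2}) gives
$$
\|f_E\|^2=nQ^N\det(1-Q^{-1}\Fr,H^1(X,\ad E)),
$$
where $\ad E$ is the sheaf of traceless endomorphisms. Define a measure $\mu$ on $\wt\Sigma_m$ by
\begin{equation}\label{eq_mu}
\mu(E)=\|f_E\|^{-2}=\frac{1+O(Q^{-1/2})}{nQ^N}.
\end{equation}
Let $\Pi$ be the orthogonal projection onto the span of the $\bar f_E$. It kills null trace functions, and
$$
\sum_{E\in\wt\Sigma_m}\mu(E)\chi_x(E)\overline{\chi_y(E)}=\la\Pi t_x,\Pi t_y\ra.
$$

\sssec{}\label{s_facts} We use two known facts.

(a) On a quasi-compact open substack of $\Bun$, the trace functions of finitely many distinct simple perverse sheaves of weight $0$ have Gram matrix $1+O(Q^{-1/2})$. This is Katz's orthogonality theorem \cite[Section 1.7]{K1}, applied to a scheme of bundles with level structure.

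(b) The closed span of the $W_D$ in $L^2(\Bun(k_m))$ is a direct integral of Hecke eigenspaces. Their parameters $E$ are Weil local systems of rank $n$, pure of weight $0$. The part where $E$ is geometrically irreducible is the image of $\Pi$.

Indeed, consider the spectral decomposition \cite{MW2}. The residual representations of the Levi subgroups, including $G$, are not generic \cite{MW1}. So the part of the spectrum induced from them is orthogonal to the $W_D$. The rest is unitarily induced from cuspidal representations, whose parameters are pure of weight $0$ by \cite{La}. The last assertion of (b) is multiplicity one.

\begin{Pp}\label{Pp_Pars}
Let $x,y\in\cB$. For all $m$ such that $F^m$ fixes $x$ and $y$,
$$
\sum_{E\in\wt\Sigma_m}\mu(E)\chi_x(E)\overline{\chi_y(E)}=
\begin{cases}1+O(Q^{-1/2}),&x=y,\\ O(Q^{-1/2}),&x\neq y.\end{cases}
$$
\end{Pp}
\begin{proof}
It suffices to prove that $\|\Pi t_x\|^2\ge1-O(Q^{-1/2})$. Indeed, (a) then gives $\|t_x-\Pi t_x\|^2=O(Q^{-1/2})$, and the same holds for $y$. The claim follows from (a) and the Cauchy--Schwarz inequality. We may assume that $x$ has a Weil structure over $k$.

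\smallskip\noindent
1) \emph{A Hecke operator that detects irreducibility.} Let $\Lambda_j$ be the Hecke operator given by the datum $(\{1,\ldots,j\},\ad^{\boxtimes j},\Qlb)$ and the sign character of the symmetric group. Its eigenvalue at a parameter $E$ is the coefficient of $(-\tau)^j$ in
$$
L(\ad E,\tau)^{-1}=\prod_{i=0}^2\det(1-\tau\Fr,H^i(X,\ad E))^{(-1)^i}.
$$
Set
$$
T=\prod_{\zeta^{n!}=1}\ \sum_{j=0}^{n^2-1}(-\zeta)^jQ^{-j}\Lambda_j.
$$
This is a polynomial in the $Q^{-j}\Lambda_j$, $j\ge 1$, with integer coefficients and constant term $1$. If $E$ is pure of weight $0$, the eigenvalue of $T$ is
$$
\prod_\zeta\det(1-\zeta Q^{-1}\Fr,H^2(X,\ad E))+O(Q^{-1/2}).
$$
For geometrically irreducible $E$ this is $1+O(Q^{-1/2})$.

For geometrically reducible $E$ it is $O(Q^{-1/2})$. Indeed, $H^2(X,\ad E)(1)$ is then the traceless part of a semisimple algebra $\End(E_{\bar k})\ne\Qlb$. The automorphism $\Fr^{n!}$ preserves each simple factor of this algebra, so it is inner, and it fixes a nonscalar element.

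\smallskip\noindent
2) \emph{An upper bound.} Take $\Phi\equiv c_mt_x$ as in Proposition~\ref{Pp_gen}, and set $\Psi=c_m^{-1}T^b\Phi$ for a large integer $b$ independent of $m$. The function $\Phi$ lies in the span of the $W_D$, its norm is bounded by a fixed power of $Q$, and $\Pi\Phi=c_m\Pi t_x$. By (b) and 1), for $b$ large enough,
\begin{equation}\label{eq_Psi}
\|\Psi\|^2\le\bigl(1+O(Q^{-1/2})\bigr)\|\Pi t_x\|^2+O(Q^{-1}).
\end{equation}

\smallskip\noindent
3) \emph{A lower bound.} The function $T^b\Phi$ is a trace function, supported on a quasi-compact open $U'\supset U$. So $\Psi$ is a linear combination of the trace functions of finitely many distinct simple perverse sheaves of weight $0$ on $U'$. These sheaves, null or not, are taken from a list independent of $m$. Let $\beta_m$ be the coefficient of $x$. By (a), whatever the other coefficients are,
$$
\|\Psi\|^2\ge\bigl(1-O(Q^{-1/2})\bigr)|\beta_m|^2.
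$$
By Lemma~\ref{Lm_null}~i), $\beta_m$ is also the coefficient of $x$ in $T^bt_x$.

Consider a monomial $\Lambda_{j_1}\cdots\Lambda_{j_r}$ with $j=\sum j_i>0$. It takes $x$ to a pure complex of weight $0$. The period of this complex at $E\in Z_x$ is $\Per_E(x)$ tensored with a vector space in degree $j$. So $x[-i]$ can be a summand of it only for $i=j$, and then the multiplicity space has weight $j$. After division by $Q^j$, the monomial contributes $O(Q^{-j/2})$ to $\beta_m$. Hence $\beta_m=1+O(Q^{-1/2})$. Comparing with (\ref{eq_Psi}), we are done.
\end{proof}

\section{Proof of Theorems~\ref{Th_LW} and \ref{Th_van}}\label{S_count}

\sssec{}\label{s_cover} Suppose that a generic subset $O_{\bc'}\subset Z_{\bc'}$ has been chosen for every cell $\bc'$. Then the complement in $Z_\bc$ of any generic subset is covered by finitely many $O_{\bc'}$ with $\bc'\prec\bc$. This follows by descending induction on $a(\bc)$, which is at most $2N$ and increases strictly when the cell decreases.

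\begin{Lm}\label{Lm_size}
Every cell $\bc$ has a generic subset $O$ such that $\mu(\wt O_m)=O(Q^{-A(\bc)})$ for all sufficiently divisible $m$.
\end{Lm}
\begin{proof}
Choose $x\in\bc$ with $x\circ J\neq0$. By Lemmas~\ref{Lm_lower} and \ref{Lm_upper}, $a_E(x)=A$ for generic $E$. The number $r=\dim H^A\Per_E(x)$ is bounded.

Consider the $r$-th exterior power of $x[A]$ in $\cT$. Its fibre at $E$ has highest degree $0$, and is one-dimensional in that degree. This line belongs to the fibre of some indecomposable summand $y[i]$. For generic $E$ we have $y\in\bc$ and $a_E(y)\le A$. Also $i\ge A$ by Lemma~\ref{Lm_gamma}. So $i=a_E(y)=A$ and $\dim H^A\Per_E(y)=1$.

Thus there is a finite set of elements $y$ such that, for generic $E$, one of them has a one-dimensional highest cohomology group in degree $A$. Suppose that $m$ is large and that $F^m$ fixes all these $y$. By purity, $|\chi_y(E)|\ge Q^{A/2}/2$ for that $y$. Since $\sum_E\mu(E)|\chi_y(E)|^2=O(1)$, the claim follows.
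\end{proof}

\begin{Pp}\label{Pp_Aa}
For every cell $\bc$, the generic subsets of $Z_\bc$ are nonempty, and $A=a$. The element $d=d^\vee$ is the unit of $J$, and $\dim H^a\Per_E(d)=1$ for generic $E$.
\end{Pp}
\begin{proof}
Let $x\in\bc$, and let $O\subset Z_\bc$ be generic. For $\bc'\prec\bc$ choose $O_{\bc'}$ as in Lemma~\ref{Lm_size}. By Lemma~\ref{Lm_upper} we may also assume that $a_E(x)\le A(\bc')-1$ on it. Then $|\chi_x|^2=O(Q^{A(\bc')-1})$ on $O_{\bc'}$. By Section~\ref{s_cover}, for sufficiently divisible $m$,
\begin{equation}\label{eq_tail}
\sum_{E\in\wt\Sigma_m-\wt O_m}\mu(E)|\chi_x(E)|^2=O(Q^{-1}).
\end{equation}
By Proposition~\ref{Pp_Pars}, the same sum over $\wt O_m$ tends to $1$. So $O$ is nonempty.

Shrink $O$ so that $\mu(\wt O_m)=O(Q^{-A})$ and $a_E(x)\le A$ on $O$. The sum over $\wt O_m$ can then tend to $1$ only if $a_E(x)=A$ for some $E\in O$. Thus every generic subset contains a point where $H^A\Per_E(x)\neq0$.

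Apply this to $x=d^\vee$. By Lemma~\ref{Lm_upper}~ii), there is $z$ with $\gamma_{d^\vee,d^\vee}^z\ne0$. By Lemma~\ref{Lm_gamma}, $\gamma_{d^\vee,z^\vee}^d\ne0$. Now Lemma~\ref{Lm_Duflo}~iii) gives $A\le a$, so $A=a$.

By the same two lemmas, $\gamma_{d^\vee,y}^z=\gamma_{y,z^\vee}^d$ equals $1$ for $y=z$ and $0$ otherwise. So $d^\vee$ is the unit of $J$. Since duality is an automorphism of $J$, we get $d=d^\vee$. Finally, for generic $E$ the number $\dim H^a\Per_E(d)$ is nonzero by Lemmas~\ref{Lm_lower} and \ref{Lm_upper}~i), and it equals its own square by Lemma~\ref{Lm_upper}~ii).
\end{proof}

\sssec{Proof of Theorem~\ref{Th_LW}} Part i) was proved in Section~\ref{S_cells}. Declare the finite unions of the $Z_x$ to be closed. One has $\Sigma=Z_\delta$. The intersection $Z_x\cap Z_y$ is the union of the $Z_z$ over the summands $z[i]$ of $x\otimes y$.

Suppose that $Z_x\subset Z_{y_1}\cup\ldots\cup Z_{y_r}$. Then $Z_x$ is a finite union of sets $Z_z$, with $z\preceq x$ and $z\preceq y_j$ for some $j$. Since generic subsets are nonempty, one of these $z$ lies in the cell of $x$. Hence $x\preceq y_j$ for some $j$. So $Z_x$ is irreducible, and $Z_x\subset Z_y$ if and only if $x\preceq y$. In particular, the cells correspond bijectively to the supports, and the generic subsets are the nonempty open ones.

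The function $a$ is bounded and increases strictly as the support decreases. So the closed sets satisfy the descending chain condition. This proves ii).

Since $J$ has a unit, Lemma~\ref{Lm_lower} gives $a_E(x)\ge a(x)$ for all $E\in Z_x$. By Lemma~\ref{Lm_upper}, equality holds generically. So the codimension of $Z_x$ is $a(x)$, and iii) follows from Lemma~\ref{Lm_Duflo} and (\ref{eq_N}).

We prove iv) for all $m$ by descending induction on $a$. Suppose first that $F^mZ\ne Z$. The sets $Z$ and $F^mZ$ have the same codimension, so $Z\cap F^mZ$ is a proper closed subset of $Z$. It contains $Z_m$, and only finitely many such subsets occur. The induction hypothesis gives the bound.

Suppose now that $F^mZ=Z$. Then $F^m$ fixes the cell of $Z$, and hence $d$. On some generic subset $O$ we have
$$
|\chi_d(E)|^2=Q^a\bigl(1+O(Q^{-1/2})\bigr).
$$
The estimate (\ref{eq_tail}) holds for $x=d$ and the present $m$, with the induction hypothesis in place of Lemma~\ref{Lm_size}. So Proposition~\ref{Pp_Pars} gives $\mu(\wt O_m)=Q^{-a}(1+O(Q^{-1/2}))$. By (\ref{eq_mu}), this means $|O_m|=Q^{N-a}(1+O(Q^{-1/2}))$. The complement of $O$ contributes $O(Q^{N-a-1})$. \qed

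\sssec{Proof of Theorem~\ref{Th_van}} By Lemma~\ref{Lm_upper}, $a_E(x)=a$ on a generic subset of $Z_x$. By Section~\ref{s_cover}, the rest of $Z_x$ is covered by finitely many sets $O_{\bc'}$ on which $a_E(x)<a(\bc')$. If $H^i\Per_E(x)\ne0$ and $|i|>a$, then $E$ lies in one of these sets, and $a(\bc')>|i|$. For the second claim apply this and Theorem~\ref{Th_LW}~iv) to the simple constituents of $K|_U$. \qed

\begin{Rem}\label{Rem_jump}
Let $V\neq 0$ be a representation of $\SL_n$, and $j\ge1$. The graded space $H^*(X,V_E)$ has even dimension $2h^0$ and odd dimension $2h^0+(2g-2)\dim V$, where $h^0=\dim H^0(X,V_E)$. Apply to it the Schur functor of the rectangle with $2j$ rows and $2j+(2g-2)\dim V$ columns. The result is nonzero if and only if $h^0\ge j$. It is the fibre at $E$ of an object of $\cT$, so the locus $h^0\ge j$ is closed.
\end{Rem}

\section{Proof of Theorem~\ref{Th_ST}}\label{S_ST}

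\sssec{} Let $\bc$ be the cell with support $Z$, and let $K$ be the direct sum of $d$, the $x_j$ and the $x_j^\vee$. Let $O\subset Z$ be a nonempty open subset on which $\Per_E(K)$ lies in degrees $\le a$ and $\dim H^a\Per_E(d)=1$. After a finite extension of $k$, we may assume that $F$ preserves $O$ and each summand of $K$.

Consider the full subcategory of $\cT$ generated by $K[a]$ under direct sums, summands and nonempty tensor products. The fibres of its objects at $E\in O$ lie in degrees $\le0$. So the functor $\omega_E$ that takes the degree $0$ part of the fibre commutes with tensor products and with the symmetry. Let $\cJ$ be the quotient of this subcategory by the morphisms killed by all $\omega_E$, $E\in O$. It is an analogue of the truncated convolution category of \cite{Lu2}.

\begin{Lm}\label{Lm_Tan}
The category $\cJ$ is a semisimple Tannakian category with unit $d[a]$, and each $\omega_E$ is a fibre functor. Its simple objects have the form $z[a]$ with $z\in\bc$, and distinct $z$ give nonisomorphic objects.
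\end{Lm}
\begin{proof}
By Lemma~\ref{Lm_Duflo}~ii), the map $\eta:\mathbf 1\to d[a]$ is nonzero at each $E\in O$. So it identifies $\omega_E(d[a])$ with $\Qlb$. For any object $Y$ the map $\eta\otimes Y$ is split injective, and it becomes bijective under each $\omega_E$. Hence it is an isomorphism in $\cJ$, and $d[a]$ is a unit.

Let $x$ be a simple summand of $K$. By Lemma~\ref{Lm_sym}, $d[-a]$ is a summand of $x\otimes x^\vee$. So $d[a]$ is a summand of $x[a]\otimes x^\vee[a]$. Take its inclusion as a coevaluation, and its projection, composed with the symmetry, as an evaluation. The two triangle compositions are scalars by (\ref{eq_hom}). Under $\omega_E$ each of them has trace $1$, because this trace is the composition of the inclusion and the projection. So the scalars are nonzero, and after rescaling $x^\vee[a]$ is dual to $x[a]$.

Thus $\cJ$ is rigid, and its unit has only scalar endomorphisms. Therefore $\dim\omega_E(Y)$, being the categorical dimension of $Y$, is independent of $E\in O$.

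An indecomposable object of our subcategory has the form $z[i]$ with $z\preceq\bc$. If $z\prec\bc$ or $i>a$, then $\omega_E(z[i])=0$ for generic $E$. This then holds for all $E\in O$, so $z[i]=0$ in $\cJ$. The case $z\in\bc$, $i<a$ does not occur, because $a_E(z)\ge a$. The remaining objects $z[a]$ are nonzero for the same reason, and (\ref{eq_hom}) finishes the proof.
\end{proof}

\sssec{Frobenius classes} Let $\Gamma$ be the Tannaka group of $\cJ$ for one of the $\omega_E$. It is reductive, and $K[a]$ is a faithful representation of it. Write $\rho_z$ for the irreducible representation given by $z[a]$.

The functor $F$ induces a tensor autoequivalence of $\cJ$ that fixes the isomorphism class of $K[a]$. So it is given by an element of the normalizer of $\Gamma$ in $\GL(\omega_E(K[a]))$. The subgroup generated by a reductive group and its centralizer has finite index in its normalizer. Hence there is a tensor isomorphism $\iota:F^{m_0}\simeq\on{id}_{\cJ}$ for some $m_0$.

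Morphisms between simple objects of $\cJ$ are morphisms of perverse sheaves. So $\iota$ gives a Weil structure over $k_{m_0}$ to every $z$ that occurs in $\cJ$. For $m_0\mid m$ and $E\in\wt O_m$, the Frobenius operators on the spaces $H^a\Per_E(z)$ are obtained by composing the tensor isomorphisms
$$
\omega_E\simeq\omega_{F^mE}\circ F^m\simeq\omega_E\circ F^m\simeq\omega_E.
$$
So they form a tensor automorphism of $\omega_E$. All fibre functors over $\Qlb$ are isomorphic, and we get a conjugacy class in $\Gamma$.

With this Weil structure $z$ is pure of some real weight $w(z)$. The eigenvalues of Frobenius on $H^a\Per_E(z)$ then have absolute value $Q^{(w(z)+a)/2}$. So $z\mapsto w(z)+a$ is a grading of the tensor category $\cJ$. Multiplying $\iota$ by a suitable tensor automorphism of the identity, we may assume that $w(z)=-a$ for all $z$.

Now the semisimple part of our conjugacy class meets a maximal compact subgroup $\Gamma_c\subset\Gamma$ in one conjugacy class $\theta_E$. Twisting the Weil structures by $(-a/2)$ makes them of weight $0$. For every $z$ occurring in $\cJ$ and every $E\in\wt O_m$, purity gives
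\begin{equation}\label{eq_theta}
\chi_z(E)=(-1)^aQ^{a/2}\bigl(\tr\rho_z(\theta_E)+O(Q^{-1/2})\bigr).
\end{equation}
This proves Theorem~\ref{Th_ST}~i).

\sssec{End of the proof} A nontrivial irreducible representation of $\Gamma_c$ is some $\rho_z$ with $z\ne d$. By Proposition~\ref{Pp_Pars},
$$
\sum_{E\in\wt\Sigma_m}\mu(E)\chi_z(E)\overline{\chi_d(E)}=O(Q^{-1/2}).
$$
By Theorem~\ref{Th_LW}~iv), the estimate (\ref{eq_tail}) holds for $z$ and $d$ whenever $m_0\mid m$. So the terms outside $\wt O_m$ contribute $O(Q^{-1})$. By (\ref{eq_mu}), (\ref{eq_theta}) and Theorem~\ref{Th_LW}~iv), the term of $E\in\wt O_m$ equals
$$
\frac{\tr\rho_z(\theta_E)+O(Q^{-1/2})}{|\wt O_m|}.
$$
This proves ii). \qed

\sssec{Proof of Corollary~\ref{Cor_H}}\label{s_cor} One has $P_{\cY}(f_E)=\chi_K(E)$ for $K=\pi_!\Qlb$. Over a finite extension of $k$, and modulo null sheaves, the class of $K|_U$ is a finite sum
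\begin{equation}\label{eq_K}
\sum_xC_x\otimes x,
\end{equation}
where $x\in\cB$ and the $C_x$ are virtual Frobenius modules. Extend $k$ further, so that no ratio of two distinct eigenvalues of one $C_x$ is a root of unity. Discard the terms with $C_x=0$. If no term remains, the period vanishes.

Otherwise, by the Skolem--Mahler--Lech theorem, the trace $c_x(m)$ of the Frobenius of $k_m$ on $C_x$ is nonzero for all large $m$. We have $\chi_K=\sum c_x(m)\chi_x$.

Let $Z$ be maximal among the sets $Z_x$ that occur, and let $a$ be its codimension. On a nonempty open subset of $Z$ only the terms with $Z_x=Z$ survive. Apply Theorem~\ref{Th_ST} to these $x$, adjusting the $C_x$ to the Weil structures it provides. Put $\nu^2=\sum|c_x(m)|^2$, the sum being over the same $x$. Then $Q^{-a/2}\nu^{-1}\chi_K$ is bounded on a nonempty open subset of $Z$, and its mean square there tends to $1$. So $\chi_K$ is nonzero on a positive proportion of $\wt Z_m$.

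On the other hand, $\chi_K$ vanishes outside the union of the $Z_x$. The corollary follows from Theorem~\ref{Th_LW}~iv), with $e=N-\min_xa(x)$. \qed

\section{Proof of Theorem~\ref{Th_lin}}\label{S_lin}

\sssec{} Fix $r>(2g-2)\binom n2$, and let $Y$ be the object of $\cT$ with fibres $\Sym^rH^*(X,\wedge^2E)$. If $E$ is not symplectic, this fibre is $\wedge^rH^1(X,\wedge^2E)[-r]=0$. If $E$ is symplectic, it is nonzero. So $Z^{sp}$ is closed, and its components are among the supports of the summands of $Y$.

The set $Z^{sp}$ contains $\Sym^{n-1}E'$ whenever $E'$ has rank $2$, is fixed by a power of $F$, and has Zariski dense monodromy in $\SL_2$. Such $E'$ exist. Indeed, by Theorem~\ref{Th_LW} there are about $Q^{3g-3}$ irreducible $\SL_2$-local systems fixed by $F^m$. The dihedral ones come from the Prym varieties of finitely many double covers, so they number $O(Q^{g-1})$. Only finitely many others have finite monodromy.

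For $E\in Z^{sp}$ write $\wedge^2E=\Qlb\oplus W$, so that $\ad E=\Sym^2E\oplus W$. The space $\mathfrak N=H^1(X,W)$ has dimension $2c$. It is the normal space to the symplectic deformations of $E$. Let $Z$ be a component of $Z^{sp}$, of codimension $a$. We show that $a=c$; the count then follows from Theorem~\ref{Th_LW}~iv).

\sssec{Proof that $a\ge c$} Here, and only here, we use that $\Aut_E$ deforms together with $E$ (\cite[Section 2]{L2}; see also \cite{GR}). Namely, a first order deformation $\xi\in H^1(X,\ad E)$ of $E$ is the eigenvalue of a flat deformation of $\Aut_E$ over the dual numbers. The connecting homomorphism of this deformation is a natural endomorphism of the functor $\Per_E$, of degree $1$. By (\ref{eq_eigen}) over the dual numbers, it acts on $\Per_E(\gm*\delta)=H_E(\gm)$ as the cup product with $\xi$. So the morphisms of $\cT$ commute with these cup products. The cup products anticommute with each other, because $H^2(X,\ad E)=0$.

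Let $E\in Z^{sp}$ and $0\ne\xi\in\mathfrak N$. On $H^*(X,\wedge^2E)$ the product with $\xi$ is injective on $H^0$. By duality it is surjective onto $H^2$. So the cohomology of this differential is an odd vector space of dimension $(2g-2)\binom n2$. Hence $\xi$ acts acyclically on the fibre of $Y$.

A finite-dimensional graded module over $\wedge^*\mathfrak N$ on which every nonzero $\xi$ acts acyclically is free \cite{AAH}. So the fibre of each summand $x[i]$ of $Y$ is free over $\wedge^*\mathfrak N$. If it is nonzero, then $2a_E(x)\ge\dim\mathfrak N=2c$. Taking $x$ with $Z_x=Z$, we get $a\ge c$.

\sssec{Proof that $a\le c$} Let $H=(\GL_s\times\GL_s)/\Gm$. Let $\cY$ be the preimage of $U$ in a component of $\Bun_H$ where $\deg L-\deg L'=s(2g-2)$. This is the case $d=d'$ of \cite[Theorem 2.1.2]{L1}. Represent its points by pairs with $\deg L=b+s^2(2g-2)$ for one large $b$, and put $h=b+(g-1)(s-2s^2)$. By \cite[Section 2.5]{L1}, up to a sign and a fixed power of $Q^{1/2}$, the quantity
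$$
\frac{|\Jac(k_m)|}{Q-1}\,(Q^h-1)\,P_{\cY}(f_E)
$$
is the coefficient of $\tau^b$ in $L(\wedge^2E,\tau)$. The first factor is the mass of the Picard stack in degree $0$.

This coefficient vanishes for $E\notin Z^{sp}$. For $E\in Z^{sp}$, we may twist the Weil structure by an $n$-th root of unity so that it preserves the symplectic form. This multiplies the period by a root of unity. Then $L(\wedge^2E,\tau)=\zeta_X(\tau)L(W,\tau)$, and the coefficient equals
$$
\frac{|\Jac(k_m)|}{Q-1}\bigl(Q^{b+1-g}L(W,Q^{-1})-L(W,1)\bigr)=\frac{|\Jac(k_m)|}{Q-1}\,(Q^h-1)\,L(W,1).
$$
We used the functional equation $L(W,Q^{-1})=Q^{-c}L(W,1)$. So $P_{\cY}(f_E)$ is $\det(1-\Fr,\mathfrak N)$ times a root of unity and a fixed power of $Q^{1/2}$.

This holds over all extensions of $k_m$. Put $K=\pi_!\Qlb$ for $\pi:\cY\to\Bun$. We conclude that the virtual Frobenius module $\Per_E(K)$ is zero off $Z^{sp}$. On $Z^{sp}$ it is nonzero, and its weights lie in a fixed interval of length $2c$.

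Expand $K$ as in (\ref{eq_K}). By Section~\ref{s_cor}, $\chi_K$ is nonzero on a positive proportion of each maximal $Z_x$. So all the $Z_x$ that occur lie in $Z^{sp}$, and $Z$ is one of them. At generic $E\in Z$ only the terms with $Z_x=Z$ survive. Let $w_+\ge w_-$ be the extreme weights of the corresponding modules $C_x$.

The part of $\Per_E(K)$ of weight $w_++a$ is, up to sign,
$$
\sum_x\on{gr}_{w_+}C_x\otimes H^a\Per_E(x).
$$
It is nonzero for some $E$, by Theorem~\ref{Th_ST} and the linear independence of characters. The part of weight $w_--a$ is dual, up to sign, to $\sum_x(\on{gr}_{w_-}C_x)^*\otimes H^a\Per_E(x^\vee)$. Here $x^\vee$ carries the Weil structure that makes the evaluation map equivariant. This part is nonzero for some $E$ for the same reason. Hence
$$
2a\le(w_++a)-(w_--a)\le2c.
$$
Theorem~\ref{Th_lin} is proved. \qed

\end{document}
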